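\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\alt}[1]{\mathrm{A}_{#1}}
\newcommand{\sym}[1]{\mathrm{S}_{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Van der Waerden's conjecture for quintics}
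\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van der Waerden conjectured in 1936 that irreducible integer polynomials whose Galois group is not the full symmetric group are rarer than reducible ones.
We prove this in degree five, by showing that for some $\delta>0$ only $O(H^{4-\delta})$ monic integer quintics of height at most $H$ have Galois group $\alt5$.
A square root of the discriminant of such a quintic $f$ determines an algebraic integer $\beta\in\Q[x]/(f)$.
If $\beta$ has small denominator in the power basis, one of its coordinates is an unexpectedly small integer, and the determinant method applies.
If the denominator is large, it confines $f$ to a sparse lattice, in which we count along lines.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1936, van der Waerden \cite{vdW} bounded the number of monic integer polynomials of degree $n$, with coefficients in $[-H,H]$, whose Galois group is not $\sym n$.
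He predicted that nearly all of these exceptions are reducible.
For $n\geq3$ the number of reducible ones is asymptotic to $\kappa_nH^{n-1}$ with $\kappa_n>0$, by Chela \cite{Che}.
The prediction, now called the \emph{strong form} of his conjecture, therefore says that there are $o(H^{n-1})$ irreducible exceptions.

Chow and Dietmann \cite{CD20} proved this for $n=3$ and $n=4$, and Bhargava \cite{Bha25} proved the bound $O(H^{n-1})$ for every $n$.
Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver, Sawin and Shusterman \cite{ACD} have since made progress on the strong form by proving a twisted Chowla conjecture over function fields.
(We know their preprint only from accounts in later papers. To the best of our knowledge it leaves degree five open.)
For quintics, Chow and Dietmann \cite{CD23} showed that the transitive solvable groups occur $O(H^{3.91})$ times, which reduces the conjecture to the single group $\alt5$.
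We settle that case:
\begin{equation}\label{eq:main}
 \#\{f=x^5+a_1x^4+\dots+a_5\in\Z[x] : |a_j|\leq H,\ \mathrm{Gal}(f)=\alt5\}\ll H^{4-\delta}
\end{equation}
for an absolute constant $\delta>0$.

Such a quintic has square discriminant, $\Delta(f)=y^2$.
If we cut the space of quintics into $O(H^3)$ parallel planes, we need to find $o(H)$ solutions on each.
The determinant method covers the integer points of a surface by some number $\Theta$ of curves and about $\Theta^2$ further points, and it succeeds here if $\Theta$ is smaller than $H^{1/2}$.
For the surface $y^2=\Delta$ it gives only $\Theta=H^{1/\sqrt2}$.

A better surface comes from an algebraic integer that can also be described in Biesel's theory of closure data \cite{Bie}.
There, a restriction on the Galois group of a rank-$n$ ring $A$ is recorded by a homomorphism $(A^{\otimes n})^G\to\Z$.
This makes sense for the ring $A=\Z[x]/(f)=\Z[\theta]$ itself, however far it is from being \'etale or maximal.
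The square root $y$ amounts to such a datum for $G=\alt5$, and the ring that classifies its refinements to $\alt4$ maps onto a ring containing the algebraic integer
\[\beta=y/f'(\theta).\]
The coefficient of $\theta^4$ in $\beta$ is $P(f)/y$, where $P$ is a polynomial of degree at most $6$ in the $a_j$.
Suppose that $\beta\in\Z[\theta]$ and that $y$ has its usual size $H^4$.
Then $w=P(f)/y$ is an integer of size only $H^2$, and for the surface $\Delta w^2=P^2$ the determinant method gives $\Theta=H^{1/\sqrt6}$.

In general $\beta$ has a denominator $m$.
We will see that $f$ then has a double root modulo $m^2$, and that the field $\Q(\theta)$ has discriminant $O(H^8/m^2)$.
The first fact is useful when $m$ is below $H^2$, and the second when $m$ is about $H^2$ or larger.

In Section~\ref{sec:closure} we construct $\beta$ and prove these properties of $m$.
Section~\ref{sec:tools} states the results that we quote.
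Section~\ref{sec:lines} counts $\alt5$-quintics on a line, and Section~\ref{sec:fields} removes those whose field has small discriminant.
Small denominators are treated in Section~\ref{sec:small} and large ones in Section~\ref{sec:large}.
Finally, in Section~\ref{sec:main} we deduce \eqref{eq:main} as Theorem~\ref{thm:main}, together with an asymptotic formula for the number of quintics whose group is not $\sym5$.

\begin{remark}
Several ingredients are borrowed.
The arguments of Section~\ref{sec:lines} adapt Bhargava's double discriminant method, and the division into cases by field discriminant is also his \cite{Bha25}.
Counting polynomials field by field follows Lemke Oliver and Thorne \cite{LOT}.
Applying the determinant method to plane sections follows Chow and Dietmann \cite{CD20,CD23}.
The congruences in Section~\ref{sec:large} are the familiar ones for square factors of a discriminant, as in \cite{BSW}.
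\end{remark}

\section{Refining an $\alt5$-closure datum}\label{sec:closure}

Write $V_k$ for the space of polynomials of degree at most $k$, and $\A=x^5+V_4$ for the affine space of monic quintics.
The \emph{height} $|u|$ of a polynomial is the largest absolute value of a coefficient.
Let $\N=\N(H)$ be the set counted in \eqref{eq:main}.
Throughout, $H$ is large, and $\eps>0$ is arbitrarily small and may change from line to line.
Implied constants may depend on $\eps$.

Let $f\in\N$, and order its roots $\theta=\theta_1,\dots,\theta_5$ so that the integer
\[y=\prod_{j<k}(\theta_j-\theta_k)\]
is positive.
The discriminant $\Delta$ has total degree $8$ in the $a_j$, so $y\ll H^4$.
Put $K=\Q(\theta)$.
Its discriminant is the square of a positive integer $c$, and $[\OK:\Z[\theta]]=y/c$.

Let $A=\Z[x]/(f)$.
Evaluating the $j$th tensor factor at $\theta_j$ gives a homomorphism $(A^{\otimes5})^{\alt5}\to\Z$.
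It is the $\alt5$-closure datum attached to a square root of $\Delta(f)$ in \cite[\S6]{Bie}.
Let $\alt4$ be the stabilizer of $1$.
By \cite[\S3.3]{Bie}, the $\alt4$-closure data that induce this datum, over varying base rings, are classified by the ring
\[(A^{\otimes5})^{\alt4}\otimes_{(A^{\otimes5})^{\alt5}}\Z.\]
The same evaluation maps this ring into $\OK$.
The image contains $\theta$, and it also contains
\[\beta=\prod_{2\leq j<k\leq5}(\theta_j-\theta_k)=\frac{y}{f'(\theta)}.\]

\begin{definition}
The \emph{denominator} $m=m(f)$ is the order of $\beta$ in $\OK/\Z[\theta]$.
For an arbitrary monic quintic with roots $\theta_j$, we also set
\[P(f)=\sum_{j=1}^5\Delta\Bigl(\frac{f}{x-\theta_j}\Bigr).\]
\end{definition}

This sum is symmetric and has degree $6$ in each root.
Hence $P\in\Z[a_1,\dots,a_5]$ has total degree at most $6$.

\begin{proposition}\label{prop:denominator}
Let $f\in\N$.
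\begin{enumerate}
\item The product $mc$ divides $y$.
\item The number $w=mP(f)/y$ is an integer, and $|w|\ll H^6/c$. In particular, $c$ divides both $\Delta(f)$ and $P(f)$.
\item There is an integer $r$ with $f(r)\equiv f'(r)\equiv0\pmod{m^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\OK/\Z[\theta]$ has order $y/c$, which gives (1).

Since $\Delta(f)=f'(\theta_j)^2\Delta(f/(x-\theta_j))$, we have $P(f)=y^2\Tr(f'(\theta)^{-2})$, and therefore $w=\Tr(m\beta/f'(\theta))$.
By Euler's formula, this is the coefficient of $\theta^4$ in $m\beta\in\Z[\theta]$, so it is an integer.
The rest of (2) follows from $P(f)=w\cdot(y/m)$ and (1).

For (3), consider the finite ring $S=\Z[\theta]/(f'(\theta))$, which has order $y^2$.
Let $e$ be its characteristic, which is also the exponent of its additive group.
For $k\in\Z$, we have $k\beta\in\Z[\theta]$ if and only if $e\mid ky$.
Thus $m=e/\gcd(e,y)$.
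As a group, $S\cong\Z/e\oplus S'$, where $S'$ has order $e'=y^2/e$.
The ideal $e'S$ is therefore a cyclic group of order $e/\gcd(e,e')$.
This order is $m^2$, because
\[v_p(e)-v_p(e')=2\bigl(v_p(e)-v_p(y)\bigr)\]
for every prime $p$.
Now $\theta$ acts on this cyclic group as some integer $r$, while $f(\theta)$ and $f'(\theta)$ act as zero.
\end{proof}

\begin{example}
For $f=x^5+ax+b$ one has $\Delta=256a^5+3125b^4$ and $P=320a^3$.
The classical $\alt5$-quintic $x^5+20x+16$ has $y=32000$ and $P=2560000$, so $P/y=80$.
\end{example}

\section{Counting points and fields}\label{sec:tools}

We use two forms of the determinant method, both as stated in \cite[\S2.2]{CD23}.
The first goes back to Bombieri and Pila \cite{BP} and to Browning and Heath-Brown \cite{BHB}.
The second is Browning's formulation \cite[Lemma~1]{Bro} of work of Salberger.
Given $F\in\Z[x_1,\dots,x_k]$ and a box $|x_j|\leq B_j$ with $B_j\geq2$, let $T$ be the largest value of $\prod B_j^{e_j}$ over the monomials $\prod x_j^{e_j}$ occurring in $F$.
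In both theorems the constants depend only on $\deg F$ and $\eps$.

\begin{theorem}\label{thm:curves}
If $k=2$ and $F$ is irreducible over $\Q$, then the box contains
\[O\bigl(T^\eps\exp(\log B_1\log B_2/\log T)\bigr)\]
integer zeros of $F$.
\end{theorem}

\begin{theorem}\label{thm:surfaces}
Suppose that $k=3$ and that $F$ is absolutely irreducible. Put
\[\Theta=\exp\bigl((\log B_1\log B_2\log B_3/\log T)^{1/2}\bigr).\]
There are $O(T^\eps\Theta)$ integer polynomials of degree $O(1)$, each coprime to $F$, such that all but $O(T^\eps\Theta^2)$ integer zeros of $F$ in the box are zeros of one of them.
\end{theorem}

\begin{corollary}\label{cor:half}
Let $f\in\N$ and $0\neq u\in V_4(\Z)$.
If $\Delta(f+zu)$ is not a square in $\Q[z]$, then $f+zu\in\N$ for only $O(H^{1/2+\eps})$ integers $z$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:curves} to $y^2-\Delta(f+zu)$, with $|z|\leq B_1=2H$ and $|y|\leq B_2\asymp H^4$.
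Here $T\geq B_2^2$.
\end{proof}

We also need three facts about number fields.

\begin{theorem}\label{thm:fields}
\leavevmode
\begin{enumerate}
\item For some $\eta>0$, there are $O(X^{1-2\eta})$ quintic fields with Galois group $\alt5$ and discriminant at most $X$.
\item There are $O(X)$ quartic fields with absolute discriminant at most $X$.
\item A quartic field contains $O(X^8)$ elements of absolute multiplicative Weil height at most $X$, with an absolute implied constant.
\end{enumerate}
\end{theorem}

Part (1) is contained in the power-saving bound for non-$\sym5$ quintic orders that Shankar and Tsimerman \cite{ST} obtain by applying the Selberg sieve to Bhargava's count \cite{Bha10}.
For (2), see \cite{Bha05} and the results on the other quartic Galois groups recalled there.
Part (3) is a special case of the theorem of Schmidt in \cite{Sch}.
\emph{We fix $\eta<1/10$ as in (1) for the rest of the paper.}

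The following standard facts will be used without comment.
In bounded degree, the height of a polynomial is comparable to its Mahler measure, so $|uv|\asymp|u||v|$.
An affine variety of dimension $k$ and bounded degree has $O(B^k)$ integer points in a cube of side $B\geq1$.
If a lattice has successive minima $\lambda_j$, then $\prod\lambda_j$ is comparable to its covolume, and each of its cosets has $O(\prod(1+B/\lambda_j))$ points in such a cube.

\section{Lines}\label{sec:lines}

\subsection{The locus of three roots}

Let $Z\subset\A$ be defined by $\Delta=P=0$.

\begin{lemma}\label{lem:Z}
\leavevmode
\begin{enumerate}
\item Over an algebraically closed field of characteristic $0$ or greater than $5$, the variety $Z$ has dimension $3$. It contains no three-dimensional affine subspace, and it meets every hyperplane in dimension at most $2$.
\item If $f\in\A(\Q)$ is irreducible and $0\neq q\in V_2(\Q)$, then $Z\cap(f+qV_2)$ has dimension at most $1$ over $\CC$.
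\end{enumerate}
\end{lemma}

\begin{proof}
If a quintic has exactly four distinct roots, then $P$ is twice a nonzero discriminant.
If it has fewer, every term of $P$ vanishes.
Thus $Z$ consists of the quintics with at most three distinct roots.
It is the union of the two irreducible threefolds of quintics $L^3g$ and $Lg^2$, with $L$ linear and $g$ quadratic.
Both contain the curve $\{(x-r)^5\}$, which lies in no hyperplane.
This proves (1).

For (2), regard $V_k$ as the space of binary forms of degree $k$ in $X,Y$.
Then $f+qV_2$ is the set of quintic forms congruent to $f$ modulo the cubic form $Q=Yq$, and $f$ is coprime to $Q$.
A quadratic form is determined by its restriction to the length-three scheme $Q=0$.
Fix a linear form $L$.
On that scheme, the equation $L^3g=f$ has at most one solution $g$.
The equation $Lg^2=f$ has finitely many, since a unit in a finite $\CC$-algebra has finitely many square roots.
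Scalars can be absorbed into $g$, so $L$ need only range over $\mathbb P^1$.
\end{proof}

For $f\in\N$, let $C=C(f)$ be the product of the primes $p>5$ that ramify in $K$.
Let $C_5=C_5(f)$ be the product of those that ramify totally.
At a prime dividing $C$, inertia is tame and is generated by a $3$-cycle, a double transposition or a $5$-cycle.
The discriminant of $K$ has valuation $2$, $2$ or $4$ accordingly, and its valuations at $2,3,5$ are bounded.
Hence
\begin{equation}\label{eq:cC}
c\asymp C\,C_5 .
\end{equation}

\begin{definition}
An \emph{integral line} with direction $0\neq u\in V_4(\Z)$ is a set $\ell=f_0+\Z u$, where $f_0\in\A(\Z)$.
It \emph{misses $Z$} if the complex line containing it is disjoint from $Z$.
A prime $p$ is \emph{active} on $\ell$ if $\Delta(f_0+zu)$ and $P(f_0+zu)$ are not both zero in $\F_p[z]$.
For $f\in\N\cap\ell$, we write $C_\ell(f)$ for the product of the active primes dividing $C(f)$.
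\end{definition}

\begin{lemma}\label{lem:line}
Suppose that $\ell$ misses $Z$ and that $|u|\ll H$.
For $Y\geq1$, the number of $f\in\N\cap\ell$ with $C_\ell(f)\geq Y$ is
\[O\Bigl(H^\eps\Bigl(1+\frac{H}{|u|Y}\Bigr)\Bigr).\]
\end{lemma}

\begin{proof}
We may take $f_0\in\N$.
The polynomials $\Delta(f_0+zu)$ and $P(f_0+zu)$ have no common complex root.
The ideal they generate in $\Z[z]$ therefore contains a nonzero integer of size $H^{O(1)}$: either their resultant, or one of them if it is a nonzero constant.
By Proposition~\ref{prop:denominator}(2), $C(f)$ divides this integer for every $f\in\N\cap\ell$.
This leaves $O(H^\eps)$ choices for $C_\ell(f)$.

Modulo an active prime, the two polynomials have at most $8$ common roots.
So once $C_\ell(f)$ is chosen, $z$ lies in $O(H^\eps)$ classes modulo $C_\ell(f)$.
Since $|z|\ll H/|u|$, the bound follows.
\end{proof}

\subsection{Varying the constant term}

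Write $\pi(f)=(a_1,\dots,a_4)$.

\begin{lemma}\label{lem:total}
Let $1\leq Y\leq H$.
The set of $f\in\N$ with $C_5\geq Y$ has $O(H^{5+\eps}Y^{-3}+H^{7/2})$ elements.
Its image under $\pi$ has $O(H^{4+\eps}Y^{-2}+H^{5/2})$ elements.
\end{lemma}

\begin{proof}
We have $f\equiv(x-r)^5\pmod{C_5}$ for some $r$.
Thus $C_5$ divides $2a_1^2-5a_2$, and $a_1$ determines $a_3,a_4,a_5$ modulo $C_5$.
There are $O(H^{1/2})$ pairs $(a_1,a_2)$ with $2a_1^2=5a_2$, and these give the second term in each bound.
Every other pair allows $O(H^\eps)$ values of $C_5$, and then $O(H/Y)$ values of each remaining coefficient.
\end{proof}

\begin{proposition}\label{prop:vertical}
For any finite set $\mathcal E\subset\Z^4$, the number of $f\in\N$ with $\pi(f)\in\mathcal E$ is $O(H^\eps(\#\mathcal E+H^{19/5}))$.
In particular, $\#\N\ll H^{4+\eps}$.
\end{proposition}

\begin{proof}
First, a given field $K$ arises from $O(H^{1+\eps})$ members of $\N$.
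Indeed, $\theta$ has Mahler measure $O(H)$.
Sorting its conjugates dyadically places it in one of $O(H^\eps)$ boxes in $K\otimes\R$, each with sides at least $1$ and volume $O(H)$.
A unit cube contains $O(1)$ points of $\OK$, since a nonzero algebraic integer has a conjugate of absolute value at least $1$.

Now consider the $f$ with $C\leq H$.
Those with $C_5\geq H^{2/5}$ number $O(H^{19/5+\eps})$, by Lemma~\ref{lem:total}.
The others have $c^2\ll H^{14/5}$ by \eqref{eq:cC}.
They too number $O(H^{19/5+\eps})$, by Theorem~\ref{thm:fields}(1) and the first paragraph.

For the $f$ with $C>H$, use the lines with direction $u=1$, which are the fibers of $\pi$.
The polynomial $\Delta(f+z)$ has leading term $5^5z^4$.
Hence it is not a square in $\Q[z]$, and every prime $p>5$ is active.
Since $\dim\pi(Z)\leq3$, only $O(H^3)$ of the relevant lines fail to miss $Z$.
These contribute $O(H^{7/2+\eps})$ by Corollary~\ref{cor:half}.
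Each remaining line contributes $O(H^\eps)$, by Lemma~\ref{lem:line} with $Y=H$.
\end{proof}

\section{Fields of small discriminant}\label{sec:fields}

\begin{definition}
Let $\N^*$ be the set of $f\in\N$ with $c>H^{2+\eta}$ and $C_5\leq H^{\eta/2}$.
\end{definition}

By \eqref{eq:cC} and Proposition~\ref{prop:denominator}, every $f\in\N^*$ satisfies
\begin{equation}\label{eq:star}
C\gg H^{2+\eta/2},\qquad m\ll H^{2-\eta},\qquad |w|\ll H^{4-\eta}.
\end{equation}

\begin{proposition}\label{prop:fields}
We have $\#(\N\setminus\N^*)\ll H^{4-\eta/2+\eps}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:vertical} and Lemma~\ref{lem:total}, only $O(H^{4-\eta+\eps})$ members of $\N$ have $C_5>H^{\eta/2}$ or $|a_1|<H^{1-\eta}$.
It remains to count those with $c\leq H^{2+\eta}$ and $|a_1|\geq H^{1-\eta}$.
Such an $f$ has a root of size $\gg H^{1-\eta}$.
Its Mahler measure is $O(H)$, so this root is $O(H)$ and the other four are $O(H^\eta)$.
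In particular, the large root is real.

Fix $K$, and fix the real embedding at which $\theta$ is large.
Let $H_K$ be the least Mahler measure of an element of $\OK\setminus\Z$.
Then $H_K\ll H$, and $H_K>1$ by Kronecker's theorem.
Divide the region of $K\otimes\R$ available to $\theta$ into $O(H^{1+4\eta}/H_K)$ cells, each of diameter at most $H_K/2$ at the chosen embedding and at most $1/2$ at the others.
The difference of two points of $\OK$ in one cell has Mahler measure less than $H_K$.
It therefore lies in $\Z$, and so it is zero.
Thus $K$ contributes $O(H^{1+4\eta}/H_K)$ polynomials.

Every element of $\OK\setminus\Z$ generates $K$.
So by Proposition~\ref{prop:vertical}, there are $O(Y^{4+\eps})$ fields with $Y\leq H_K<2Y$.
By Theorem~\ref{thm:fields}(1), the total number of fields with $c\leq H^{2+\eta}$ is
\[O\bigl(H^{(4+2\eta)(1-2\eta)}\bigr)=O(H^{4-6\eta}).\]
Each dyadic range of $H_K$ therefore contributes
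\[\ll H^{1+4\eta+\eps}\,\frac{\min(Y^4,H^{4-6\eta})}{Y}\leq H^{1+4\eta+\eps}\,H^{\frac34(4-6\eta)}=H^{4-\eta/2+\eps}.\qedhere\]
\end{proof}

\section{Small denominators}\label{sec:small}

We now cut $\A$ into planes.
Some care is needed because $\Delta$ restricts to a square on certain lines, such as those constructed by Mestre \cite{Mes}.

\begin{definition}
A complex line $f+\CC u$ in $\A$ is \emph{special} if $f$ and $u$ are coprime and $\Delta(f+zu)$ is a square in $\CC[z]$.
\end{definition}

\begin{lemma}\label{lem:planes}
There is a two-dimensional subspace $W\subset V_4$, defined over $\Q$, such that the planes parallel to $W$ have the following properties as points of the three-dimensional space $\A/W$.
\begin{enumerate}
\item Those containing a special line lie in a subvariety of dimension at most $1$.
\item On every plane outside a subvariety of dimension at most $2$, the restriction of $\Delta$ is absolutely irreducible of degree $8$, and the restriction of $P$ is nonzero.
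\end{enumerate}
\end{lemma}

\begin{proof}
A special line gives a map $-f/u\colon\mathbb P^1\to\mathbb P^1$ of degree $5$, whose ramification divisor has degree $8$.
The part of this divisor above a finite point $z_0$ has degree equal to the order of $\Delta(f+zu)$ at $z_0$, which is even.
The part above $\infty$ then has even degree as well.
So there are at most four branch points.

By the Riemann existence theorem, there are finitely many maps of degree $5$ with given branch points, up to automorphisms of the source.
The maps with at most four branch points therefore form a set of dimension at most $4+3$.
Composing $-f/u$ with automorphisms of the target gives a three-dimensional family of such maps.
Each of them determines the span of $f$ and $u$, and hence the line.
Thus the special lines form a constructible set of dimension at most $4$.

A given direction lies in a three-dimensional family of subspaces $W$.
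The pairs consisting of a special line and a subspace $W$ containing its direction therefore form a set of dimension at most $7$.
The Grassmannian of all $W$ has dimension $6$, so (1) holds for general $W$.

The polynomial $\Delta$ is absolutely irreducible of degree $8$, so by Bertini's theorem (2) also holds for general $W$.
Finally, rational points are Zariski dense in the Grassmannian.
\end{proof}

\begin{proposition}\label{prop:small}
Put $\alpha=\eta/64$.
The number of $f\in\N^*$ with $m\leq H^\alpha$ is $O(H^{4-\alpha+\eps})$.
\end{proposition}

\begin{proof}
Fix $W$ as in Lemma~\ref{lem:planes}, and fix a basis of $V_4(\Z)$ whose first two vectors span $W$.
Then $\N$ lies in $O(H^3)$ planes parallel to $W$, and on each of them its points have integer coordinates $s,t\ll H$.

The $O(H)$ planes containing a special line contribute $O(H^3)$ points.
On any other plane, every rational line contains $O(H^{1/2+\eps})$ members of $\N$.
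This follows from Corollary~\ref{cor:half}, because an irreducible quintic is coprime to every nonzero $u\in V_4(\Q)$.
In particular, the $O(H^2)$ further planes excluded in Lemma~\ref{lem:planes}(2) contribute $O(H^{7/2+\eps})$.

Now fix one of the remaining planes and a value of $m$.
By Proposition~\ref{prop:denominator}, each $f$ to be counted gives an integer zero of
\[F(s,t,w)=\Delta(s,t)\,w^2-m^2P(s,t)^2.\]
On our plane $\Delta$ is absolutely irreducible, and it does not divide $P$, whose degree is smaller.
So $F$ is primitive as a polynomial in $w$ and has no root in $\CC(s,t)$.
Hence $F$ is absolutely irreducible.

By \eqref{eq:star}, we may apply Theorem~\ref{thm:surfaces} with $B_1=B_2=B$ and $B_3=B^{4-\eta}$, for some $B\asymp H$.
The polynomial $F$ contains a monomial $s^jt^{8-j}w^2$, so $T\geq B^{16-2\eta}$.
Therefore
\[\frac{\log\Theta}{\log B}\leq\sqrt{\frac{4-\eta}{16-2\eta}}\leq\frac12\sqrt{1-\frac\eta8}\leq\frac12-\frac{\eta}{32}.\]

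Eliminate $w$ between $F$ and each auxiliary polynomial, and factor the result over $\Q$.
Apart from $O(H^\eps\Theta^2)$ exceptions, the points $(s,t)$ then lie on $O(H^\eps\Theta)$ plane curves of bounded degree, each irreducible over $\Q$.
A curve of degree at least $2$ has $O(H^{1/2+\eps})$ points in our range, by Theorem~\ref{thm:curves}.
We have already obtained the same bound for members of $\N$ on a line.
So this plane and this $m$ contribute
\[\ll H^\eps(\Theta^2+\Theta H^{1/2})\ll H^{1-\eta/32+\eps}.\]
Summing over $O(H^3)$ planes and at most $H^\alpha$ values of $m$ gives the result.
\end{proof}

\section{Large denominators}\label{sec:large}

For a positive integer $d\leq H^2$ and a residue class $r$ modulo $d$, set
\[\Lambda=\Lambda(d,r)=\{u\in V_4(\Z): d^2\mid u(r),\ d\mid u'(r)\}.\]
This lattice has index $d^3$ and does not depend on the representative $r$.
The monic quintics satisfying the same two congruences form a coset of $\Lambda$.
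Let $N(d,r)$ be the number of members of $\N^*$ in that coset.
Writing $\lambda_1\leq\dots\leq\lambda_5$ for the successive minima of $\Lambda$ with respect to the height, we have the trivial bound
\[N(d,r)\ll\Pi:=\prod_{j=1}^5\Bigl(1+\frac H{\lambda_j}\Bigr).\]
We first improve this by counting along lines, and then sum over $d$ and $r$.

\subsection{Lines in a lattice}

\begin{lemma}\label{lem:lattice}
Let $W\subset V_4$ be spanned by vectors of $\Lambda$ of height at most $U$.
Suppose either that $\dim W=4$, or that $W=qV_2$ for some nonzero $q\in V_2(\Q)$.
Then
\[N(d,r)\ll H^\eps\,\Pi\,\frac{U+\sqrt d}{H}.\]
\end{lemma}

\begin{proof}
We may assume $U\leq H$.
Put $k=\dim W$, and choose a basis $e_1,\dots,e_k$ of $\Lambda\cap W$ with $|e_j|\ll U$.
Let $R$ be a large integer, depending only on $\eta$.
Let $\mathcal U$ be the set of the $R^k$ vectors $\sum n_je_j$ with $1\leq n_j\leq R$.
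We claim that for each $f$ counted by $N(d,r)$, there is a $u\in\mathcal U$ such that
\begin{equation}\label{eq:good}
\ell=f+\Z u\ \text{ misses }Z\qquad\text{and}\qquad C_\ell(f)\geq H^2/d.
\end{equation}

By Lemma~\ref{lem:Z}, the intersection $Z\cap(f+W)$ has dimension at most $k-2$.
Also $f\notin Z$.
The directions in $W$ of the lines through $f$ that meet $Z$ thus lie in a cone of bounded degree and of dimension at most $k-1$.
So the first condition fails for a proportion $O(1/R)$ of $\mathcal U$.

Next let $p>R$ be a prime dividing $C(f)$ but not $d$.
The $e_j$ extend to a basis of $\Lambda$, so they remain independent modulo $p$.
By Lemma~\ref{lem:Z}(1), one of $\Delta(f+\sum n_je_j)$ and $P(f+\sum n_je_j)$ is a nonzero polynomial in the $n_j$ modulo $p$.
Its degree is at most $8$, so $p$ is inactive for a proportion at most $8/R$ of $\mathcal U$.
Weight each such $p$ by $\log p$ and average over $\mathcal U$.
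For at least half of the $u$, the inactive ones among these primes have product at most $C^{16/R}$, and then
\[C_\ell(f)\gg C^{1-16/R}/d.\]
For large $R$, the claim now follows from \eqref{eq:star}.

Fix $u\in\mathcal U$.
An integral line with direction $u$ through one of our $f$ contains $\gg H/|u|$ points of the coset that have height $O(H)$.
Hence there are $O(\Pi|u|/H)$ such lines.
By Lemma~\ref{lem:line}, the number of $f$ satisfying \eqref{eq:good} for this $u$ is
\[\ll H^\eps\,\Pi\,\frac{|u|}H\Bigl(1+\frac{d}{|u|H}\Bigr)\ll H^\eps\,\Pi\,\frac{U+d/H}{H}.\]
Since $d/H\leq\sqrt d$, summing over $\mathcal U$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:lattice}
\leavevmode
\begin{enumerate}
\item If $\lambda_5\leq H$, then $N(d,r)\ll H^{4+\eps}d^{-9/4}$.
\item If $\lambda_5>H$, and we put $\lambda_j'=\min(\lambda_j,\sqrt d)$, then
\[N(d,r)\ll\frac{H^{3+\eps}\sqrt d}{\lambda_1'\lambda_2'\lambda_3'\lambda_4'}.\]
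\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) we have $\Pi\ll H^5/d^3$, so it suffices to apply Lemma~\ref{lem:lattice} with $U\ll d^{3/4}$.
Consider the lattice $\{q\in V_2(\Z):d\mid q(r)\}$, which has index $d$.
Let $q_1,q_2,q_3$ be independent vectors realizing its successive minima $\mu_1\leq\mu_2\leq\mu_3$.
Every product $q_jq_k$ lies in $\Lambda$.
Let $c_0>0$ be a small absolute constant.

If $\mu_2\geq c_0d^{1/4}$, then the three products $q_1q_j$ span $q_1V_2$.
They have height $\ll\mu_1\mu_3\ll d/\mu_2\ll d^{3/4}$.
Otherwise, the resultant of $q_1$ and $q_2$ as binary quadratic forms is divisible by $d$ and is smaller than $d$ in absolute value.
It is therefore zero, and $q_1,q_2$ span $LV_1$ for some $L\in V_1(\Q)$.
Then $q_1^2,q_1q_2,q_2^2$ span $L^2V_2$ and have height $O(d^{1/2})$.

In case (2) we have $\Pi\ll\prod_{j\leq4}(1+H/\lambda_j)$.
Take $W$ to be the span of vectors realizing the first four minima, and $U=\lambda_4$.
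If $\lambda_4\leq\sqrt d$, then Lemma~\ref{lem:lattice} gives the assertion directly.
If $\lambda_4>\sqrt d$, then
\[N(d,r)\ll H^\eps\prod_{j\leq3}\Bigl(1+\frac H{\lambda_j}\Bigr),\]
by that lemma when $\lambda_4\leq H$ and by the trivial bound otherwise.
This suffices, since $\lambda_4'=\sqrt d\leq H$.
\end{proof}

\subsection{Lattices with a short vector}

We will need Corollary~\ref{cor:lattice}(2) only when $d=p$ is prime.
In that case $\Lambda=\m^2\cap V_4(\Z)$, where $\m=(p,x-r)$ is a maximal ideal of $\Z[x]$.
The associated graded ring at $\m$ is a polynomial ring in two variables over $\F_p$, so the $\m$-adic order of a product is the sum of the orders.

Moreover, for nonconstant polynomials $g$ and $u$,
\begin{equation}\label{eq:res}
g\in\m\ \text{ and }\ u\in\m^2\quad\Longrightarrow\quad p^2\mid\Res(g,u).
\end{equation}
Indeed, the cokernel of the Sylvester matrix surjects onto $\Z[x]/((g)+\m^2)$, which has order $p^2$ or $p^3$.

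\begin{lemma}\label{lem:quartic}
Let $H^{1/2}\leq M\leq H^2$ and $1\leq\lambda\ll\sqrt M$.
There are $O(H^\eps\lambda^4)$ pairs $(p,r)$ with $M\leq p<2M$ for which $\Lambda(p,r)$ contains a primitive squarefree polynomial $v$ of height $O(\lambda)$.
\end{lemma}

\begin{proof}
The prime $p$ divides the nonzero discriminant of $v$, and $r$ is a root of $v$ modulo $p$.
So each $v$ belongs to $O(1)$ pairs, and it is enough to count the $v$.
Those that are reducible or have degree at most $3$ number $O(\lambda^{4+\eps})$.

Suppose that $v$ is an irreducible quartic, and let $D$ be the discriminant of the field $\Q[x]/(v)$.
Then $D$ divides $\Delta(v)$.
The leading coefficient of $v$ is smaller than $p$ in absolute value, so it is a $p$-adic unit.
Since $v\in\m^2$, the order $\Z_p[x]/(v)$ is not regular, and so is not maximal.
Hence $p^2D$ divides $\Delta(v)$, and
\[|D|\ll\lambda^6/M^2\ll\lambda^2.\]
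By Theorem~\ref{thm:fields}(2), there are $O(\lambda^2)$ such fields.
A root of $v$ has absolute height $O(\lambda^{1/4})$, so by Theorem~\ref{thm:fields}(3) each field accounts for $O(\lambda^2)$ polynomials $v$.
\end{proof}

\begin{lemma}\label{lem:skew}
Let $H^{1/2}\leq M\leq H^2/2$.
The sum of $N(p,r)$ over all pairs with $p$ prime, $M\leq p<2M$ and $\lambda_5>H$ is
\[O\bigl(H^{3+\eps}M^{1/2}+H^{15/4+\eps}\bigr).\]
\end{lemma}

\begin{proof}
Give each pair the weight $(\lambda_1'\lambda_2'\lambda_3'\lambda_4')^{-1}$.
By Corollary~\ref{cor:lattice}(2), a set of pairs contributes $O(H^{3+\eps}M^{1/2})$ times its total weight.
There are $O(M^2)$ pairs in all, so those with $\lambda_1\geq\sqrt p$ have total weight $O(1)$.

Sort the other pairs into dyadic ranges $\lambda\leq\lambda_1<2\lambda$, where $\lambda\ll\sqrt M$.
Each pair in this range has weight at most $\lambda^{-4}$.
Let $u_1$ be a shortest nonzero vector of $\Lambda$; its content is prime to $p$.
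Let $v$ be the product of its distinct primitive irreducible factors of positive degree.
The pairs with $v\in\m^2$ have total weight $O(H^\eps)$, by Lemma~\ref{lem:quartic}.

If $v\notin\m^2$, then exactly one of these factors, say $g$, lies in $\m$.
Its $\m$-adic order is $1$, so $g^2\mid u_1$.
Thus $|g|\ll\lambda^{1/2}$, and $g$ has degree $1$ or $2$.

Suppose that $\deg g=2$.
Since $g$ and $p$ leave at most two choices of $r$, there are $O(\lambda^{3/2}M)$ such pairs.
Let $u\in\Lambda$ be independent of $u_1$, so that $g^2\nmid u$.
If $g\nmid u$, then \eqref{eq:res} gives
\[p^2\ll|g|^4|u|^2\ll p|u|^2.\]
(For constant $u$ this is clear, since $p^2\mid u$.)
If $u=gh$, then $h\in\m$ is coprime to $g$ and has degree at most $2$.
Their nonzero resultant is divisible by $p$, so $p\ll|g|^2|h|^2\ll|u|^2$.
In both cases $|u|\gg\sqrt p$.
Hence $\lambda_2\gg\sqrt p$, and these pairs have total weight
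\[\ll\lambda^{3/2}M\cdot\lambda^{-1}M^{-3/2}\ll1.\]

Finally, suppose that $\deg g=1$.
There are $O(\lambda M)$ such pairs, of total weight $O(M\lambda^{-3})$.
We may ignore a pair unless $\m^2$ contains some $f\in\N^*$.
In that case $\Res(g,f)\neq0$, and \eqref{eq:res} gives
\[M^2\ll|g|^5H\ll\lambda^{5/2}H.\]
These pairs therefore contribute
\[\ll H^{3+\eps}M^{3/2}(H/M^2)^{6/5}=H^{21/5+\eps}M^{-9/10}\leq H^{15/4+\eps}.\qedhere\]
\end{proof}

\subsection{Summing over denominators}

\begin{proposition}\label{prop:large}
The number of $f\in\N^*$ with $m>H^\alpha$ is $O(H^{4-\alpha/4+\eps})$.
\end{proposition}

\begin{proof}
If $m$ has a prime factor greater than $H^\alpha$, let $d$ be such a prime.
Otherwise, multiplying prime factors of $m$ one at a time produces a divisor $d$ with $H^\alpha<d\leq H^{2\alpha}$.
In both cases $H^\alpha<d\ll H^{2-\eta}$ by \eqref{eq:star}.
By Proposition~\ref{prop:denominator}(3), $f$ is counted by $N(d,r)$ for some $r$ modulo $d$.

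By Corollary~\ref{cor:lattice}(1), the pairs $(d,r)$ with $\lambda_5\leq H$ contribute
\[\ll H^{4+\eps}\sum_{d>H^\alpha}d\cdot d^{-9/4}\ll H^{4-\alpha/4+\eps}.\]
Since $d^2V_4(\Z)\subset\Lambda$, we have $\lambda_5\leq d^2$.
The remaining pairs thus have $d>H^{1/2}$, and so $d$ is prime.
Summing Lemma~\ref{lem:skew} over dyadic $M\ll H^{2-\eta}$ bounds their contribution by $O(H^{4-\eta/2+\eps})$.
\end{proof}

\section{Van der Waerden's conjecture in degree five}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that the number of monic integer quintics of height at most $H$ with Galois group $\alt5$ is $O(H^{4-\delta})$.
Any $\delta<\eta/256$ will do.
\end{theorem}

\begin{proof}
Every member of $\N$ is counted in one of Propositions~\ref{prop:fields}, \ref{prop:small} and \ref{prop:large}.
The smallest of the three savings is $\alpha/4=\eta/256$.
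\end{proof}

\begin{corollary}
There are $O(H^{4-\delta})$ irreducible monic integer quintics of height at most $H$ whose Galois group is not $\sym5$.
The number of all monic integer quintics of height at most $H$ whose Galois group is not $\sym5$ is
\[\kappa_5H^4+O(H^{4-\delta}).\]
\end{corollary}

\begin{proof}
A transitive subgroup of $\sym5$ other than $\sym5$ and $\alt5$ is solvable.
There are $O(H^{3.91})$ irreducible solvable quintics by \cite[Theorem~1.1]{CD23}, so the first assertion follows from Theorem~\ref{thm:main}.
The second follows because there are $\kappa_5H^4+O(H^{3+\eps})$ reducible quintics; see \cite{Che} and \cite[Appendix~B]{CD20}.
\end{proof}

\begin{remark}
The saving $\delta$ is very small, and we have not optimized it.
The critical range is $c\approx H^2$, where the bounds of Sections~\ref{sec:fields}, \ref{sec:small} and \ref{sec:large} all approach $H^4$.
They overlap only because of the power saving in Theorem~\ref{thm:fields}(1).
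The construction of $\beta$ and $m$ works in every degree, but our proof also depends on the counts of quartic and quintic fields, and we make no claim here for $n\geq6$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACD}
T.~C. Anderson, S.~Chow, R.~Dietmann, D.~Hokken, P.~Koymans, R.~J. Lemke Oliver, W.~Sawin and M.~Shusterman.
The strong form of Van der Waerden's conjecture via twisted Chowla.
arXiv:2608.22297, 2026.

\bibitem{Bha05}
M.~Bhargava.
The density of discriminants of quartic rings and fields.
\emph{Ann. of Math.} 162 (2005), 1031--1063.

\bibitem{Bha10}
M.~Bhargava.
The density of discriminants of quintic rings and fields.
\emph{Ann. of Math.} 172 (2010), 1559--1591.

\bibitem{Bha25}
M.~Bhargava.
Galois groups of random integer polynomials and van der Waerden's Conjecture.
\emph{Ann. of Math.} 201 (2025), 339--377.

\bibitem{BSW}
M.~Bhargava, A.~Shankar and X.~Wang.
Squarefree values of polynomial discriminants I.
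\emph{Invent. Math.} 228 (2022), 1037--1073.

\bibitem{Bie}
O.~Biesel.
Galois closure data for extensions of rings.
arXiv:1601.07389, 2016.

\bibitem{BP}
E.~Bombieri and J.~Pila.
The number of integral points on arcs and ovals.
\emph{Duke Math. J.} 59 (1989), 337--357.

\bibitem{Bro}
T.~D. Browning.
Power-free values of polynomials.
\emph{Arch. Math.} 96 (2011), 139--150.

\bibitem{BHB}
T.~D. Browning and D.~R. Heath-Brown.
Plane curves in boxes and equal sums of two powers.
\emph{Math. Z.} 251 (2005), 233--247.

\bibitem{Che}
R.~Chela.
Reducible polynomials.
\emph{J. London Math. Soc.} 38 (1963), 183--188.

\bibitem{CD20}
S.~Chow and R.~Dietmann.
Enumerative Galois theory for cubics and quartics.
\emph{Adv. Math.} 372 (2020), 107282.

\bibitem{CD23}
S.~Chow and R.~Dietmann.
Towards van der Waerden's conjecture.
\emph{Trans. Amer. Math. Soc.} 376 (2023), 2739--2785.

\bibitem{LOT}
R.~J. Lemke Oliver and F.~Thorne.
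Upper bounds on polynomials with small Galois group.
\emph{Mathematika} 66 (2020), 1054--1059.

\bibitem{Mes}
J.-F. Mestre.
Extensions r\'eguli\`eres de $\Q(T)$ de groupe de Galois $\tilde A_n$.
\emph{J. Algebra} 131 (1990), 483--495.

\bibitem{Sch}
W.~M. Schmidt.
Northcott's theorem on heights I. A general estimate.
\emph{Monatsh. Math.} 115 (1993), 169--181.

\bibitem{ST}
A.~Shankar and J.~Tsimerman.
Counting $S_5$-fields with a power saving error term.
\emph{Forum Math. Sigma} 2 (2014), e13.

\bibitem{vdW}
B.~L. van der Waerden.
Die Seltenheit der reduziblen Gleichungen und der Gleichungen mit Affekt.
\emph{Monatsh. Math. Phys.} 43 (1936), 133--147.

\end{thebibliography}

\end{document}
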